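\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title[Conical singularities on quadratic cylinders]{Conical singularities accumulating on arbitrary quadratic cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
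Let $C_{p,q}$ be any area-minimizing quadratic cone and let $\ell\ge1$. We construct an entire minimal hypersurface in Euclidean space with a single singular point, whose tangent cone is $C_{p+\ell,q}$ at that point and $C_{p,q}\times\R^\ell$ at infinity. Given a closed set $K\subset\R^\ell$ and a locally finite subset $P$ of its complement, we then construct a minimal hypersurface in a smooth conformally Euclidean metric with singular set $K\cup P$. Its tangent cone is $C_{p,q}\times\R^\ell$ on $K$ and $C_{p+\ell,q}$ on $P$. If $p\ge C_*\ell^2$, for an absolute constant $C_*$, both hypersurfaces are area-minimizing. Halavati and Spolaor obtained stationary examples for $p=q=3$, $\ell=1$ and $K$ a point. The case $\ell=1$ of our results answers their two follow-up questions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The singular set of an $n$-dimensional area-minimizing hypersurface is $(n-7)$-rectifiable and has locally finite measure \cite{Sim95,NV}. The simplest models for its non-isolated points are the cylinders over the quadratic cones
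\[
 C_{p,q}=\{(x,z)\in\R^{p+1}\times\R^{q+1}:q|x|^2=p|z|^2\},\qquad p,q\ge1 .
\]
The cone $C_{p,q}$ is area-minimizing exactly when $p+q\ge7$, or $p+q=6$ and $p,q\ge2$. In these cases $C_{p,q}\times\R^\ell$ is now known to be unique whenever it occurs as a multiplicity-one tangent cone \cite{Sim94,Sz20,FTW,HZ}.

The tangent cone says little about the nearby singular set. This set can be a single point \cite{Sz21} or, in a smooth metric, any closed subset of the spine \cite{Sim23,Liu}. Halavati and Spolaor \cite{HSp} showed that the nearby singularities can also be of a different type. They constructed a stationary hypersurface, in a smooth metric near the origin of $\R^9$, on which $C_{4,3}$ singularities converge to a point with tangent cone $C_{3,3}\times\R$. They asked whether this happens for every minimizing $C_{p,q}$, and noted that spines of higher dimension might need new techniques. They left stability and area minimization open.

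We treat all minimizing quadratic cones, all spines and all accumulation sets, and we obtain area-minimizing examples. We work in $\R^{n+1}=\R^{p+1}_x\times\R^{q+1}_z\times\R^\ell_y$, identify $\R^\ell$ with the spine $\{x=z=0\}$, and write
\[
 V=C_{p,q}\times\R^\ell,\qquad
 C_{p+\ell,q}=\{q(|x|^2+|y|^2)=(p+\ell)|z|^2\}.
\]
For a function $u(x,y)\ge0$ we put $S(u)=\{|z|=u(x,y)\}$. The set of tangent cones of $\Sigma$ at $y$ is denoted by $\Tan(\Sigma,y)$. All hypersurfaces and cones have multiplicity one.

\begin{theorem}[Accumulation on a closed set]\label{thm:main}
Let $C_{p,q}$ be area-minimizing and let $\ell\ge1$. Let $K\subset\R^\ell$ be closed, and let $P\subset\R^\ell\setminus K$ have no accumulation point outside $K$. Fix $k_0\ge1$ and $\delta>0$. There exist $F\in C^\infty(\R^{n+1})$ and a Lipschitz function $u\ge0$ such that $\Sigma=S(u)$ is stationary for $g=e^{2F}g_{\rm euc}$ and the following hold.
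\begin{enumerate}
\item $\Sing\Sigma=K\cup P$, and
\[
 \Tan(\Sigma,y)=\{C_{p,q}\times\R^\ell\}\quad(y\in K),\qquad
 \Tan(\Sigma,y)=\{C_{p+\ell,q}\}\quad(y\in P).
\]
\item $F$ vanishes near each point of $P$, vanishes to infinite order on $K$, and satisfies $\|F\|_{C^{k_0}}\le\delta$. Outside the $\delta$-neighborhood of the spine, $F=0$ and $\Sigma=V$.
\item If $p\ge C_*\ell^2$, where $C_*$ is an absolute constant, then $\Sigma$ is area-minimizing in $(\R^{n+1},g)$.
\end{enumerate}
\end{theorem}

The choice $\ell=1$, $K=\{0\}$, $P=\{2^{-k}:k\ge1\}$ answers Follow-up question~2 of \cite{HSp}. Its special case $p=q=3$ is their main theorem. To our knowledge, part (3) gives the first area-minimizing hypersurfaces on which singular points with regular tangent cones accumulate at a point with a cylindrical one.

\begin{remark*}
Exchanging $x$ and $z$ gives the same theorem with $C_{p,q+\ell}$ on $P$. There is no condition on $q$ in (3). Hence, for each $\ell$, all but finitely many of the cylinders $C_{p,q}\times\R^\ell$ occur in area-minimizing examples.
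\end{remark*}

The passage from one cone to the other is modeled on an entire Euclidean hypersurface, called a \emph{connector} in \cite{HSp}. The case $\ell=1$ of the next theorem answers Follow-up question~1 of that paper.

\begin{theorem}[Connectors for all quadratic cylinders]\label{thm:connector}
Let $C_{p,q}$ be area-minimizing and let $\ell\ge1$. There is a Lipschitz function $U=U(|x|,|y|)$ on $\R^{p+1}\times\R^\ell$, smooth and positive away from the origin, such that $M=S(U)$ is stationary in Euclidean $\R^{n+1}$ and
\[
 \Sing M=\{0\},\qquad \lim_{\rho\downarrow0}\rho^{-1}M=C_{p+\ell,q},\qquad
 \lim_{\rho\to\infty}\rho^{-1}M=C_{p,q}\times\R^\ell .
\]
Both limits hold as varifolds, and smoothly away from the singular sets of the cones. If $p\ge C_*\ell^2$, then $M$ is area-minimizing.
\end{theorem}

\subsection{Relation to earlier constructions and rigidity results}
For $P=\varnothing$, examples like those of Theorem~\ref{thm:main} are due to Simon \cite{Sim23}, and Liu \cite{Liu} proved that they are area-minimizing in nearly all cases. The nonproduct examples of Mazzeo--Parker \cite{MP} have non-isolated singularities with cylindrical tangent cones. For $\ell\ge2$ our hypersurfaces are not products of those in \cite{HSp} with a Euclidean factor, since the points of $P$ are isolated singularities.

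By Edelen--Sz\'ekelyhidi \cite{ES}, an entire stationary hypersurface asymptotic to $V$ and lying on one side of it is a product, so every connector crosses $V$. For $p+q=6$, Huang--Zhao \cite[Theorem~1.4]{HZ} showed that the leading term of a nonproduct hypersurface asymptotic to $V$ is governed by a linear or quadratic polynomial in $y$. Their theorem applies to our connectors over $C_{3,3}$, $C_{2,4}$ and $C_{4,2}$ for every $\ell$.

\subsection{The construction: main ingredients}
Three ideas come from \cite{HSp}: prescribing the minimum height of a symmetric graph and sending it to zero, rescaling at the transition between the two cones, and combining radial correctors with a conformal change of metric. The remaining steps are different.

\smallskip\noindent\emph{Constructing the connector.}
We solve the Dirichlet problem with constant data on an infinite tube with a small bulge. The solution is then monotone both under translations in $y$ and under rotations from $y$ towards $x$. Constant data on elongated domains are used in a similar way to construct translating solitons \cite{Wang,HIMW}. An ODE argument shows that only two cones have both monotonicity properties. The cylinder cannot be the tangent cone at the origin, because the bounded positive Jacobi field $u_{y_1}$ would then blow up there. This is in the spirit of Simon's strict maximum principle \cite{Sim87}. No densities or second variations need to be computed.

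\smallskip\noindent\emph{Gluing the singularities.}
We glue the solution on the tube rather than the entire connector. It converges exponentially to a Hardt--Simon leaf, so a cutoff suffices. The expansion of the connector at infinity, the $A_2$ estimates and the matching to all orders of \cite{HSp} are therefore not needed.

\smallskip\noindent\emph{Minimizing area.}
We prove that a symmetric minimal graph with $|Du|^2\le q/200$ is area-minimizing. The proof uses a subcalibration \cite{DP,Liu}, related to Lawlor's calibrations \cite{Law}, which requires no bound on $D^2u$. For large $p$ a Bernstein argument gives the gradient bound.

\subsection{Remaining questions}
One would like area minimization for all $(p,q,\ell)$, and we do not prove this. Our constant $C_*$ is very large and has not been optimized. In particular the question remains open in $\R^9$. We also do not address the conjecture in \cite{HSp} that such accumulation is impossible in analytic metrics.

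\subsection{Organization}
Section~\ref{sec:connector} derives the existence of the connector from two propositions, which are proved in Sections~\ref{sec:dirichlet} and~\ref{sec:classification}. Section~\ref{sec:decay} proves the exponential convergence and Section~\ref{sec:gluing} performs the gluing. The minimizing statements are proved in Section~\ref{sec:minimizing}.

\section{Construction of the connector}\label{sec:connector}
\subsection{Notation and preliminary results}
Put $m=p+q$, $d=p+1+\ell$, $X=(x,y)\in\R^d$, $t=|x|$, $s=|y|$, and
\[
 c_0=\sqrt{q/p},\qquad c_1=\sqrt{q/(p+\ell)},\qquad c_2=\sqrt{q/d}.
\]
Thus $V=S(c_0t)$ and $C_{p+\ell,q}=S(c_1|X|)$. Constants $c,C>0$ may depend on $p,q,\ell$. We fix a smooth cutoff $0\le\chi\le1$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

Given $u$, write $W=\sqrt{1+|Du|^2}$, $a^{ij}=\delta_{ij}-u_iu_j/W^2$, $\cL=a^{ij}\partial_{ij}$ and $\langle\nabla f,\nabla\tilde f\rangle=a^{ij}f_i\tilde f_j$. Where $u>0$, the mean curvature of $S(u)$, for the normal $\nu$ pointing towards increasing $|z|$, is $-Q(u)/W$, where
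\[
 Q(u)=\cL u-\frac qu .
\]
The linearization of $Q$ at $u$ is $\cJ_u=\cL-2\langle\nabla\log W,\nabla\,\cdot\,\rangle+q/u^2$. If $\cL u=f$ and $Y$ is a Killing field of $\R^d$, differentiation gives
\begin{align}
 \cL(Yu)-2\langle\nabla\log W,\nabla(Yu)\rangle&=Yf,\label{eq:killing}\\
 W^2\,\cL\log W&=a^{ij}u_{ik}u_{jk}+Du\cdot Df.\label{eq:logW}
\end{align}
We use three known results.

\smallskip\noindent\emph{(a) The gradient estimate} \cite[Theorem~8.1]{FS}. If $u>0$ solves $Q(u)=0$ in a ball $B_\rho\subset\R^d$, then $|Du|$ is bounded at the center in terms of $d$, $q$ and $\rho^{-1}\sup u$.

\smallskip\noindent\emph{(b) The foliation} \cite{HS}. The region $\{|z|>c_0t\}$ is foliated by the minimal hypersurfaces $S(h_a)$, $a>0$, where $h_a(t)=ah(t/a)$, $h(0)=1$ and $0\le h'<c_0$. We set $h_0=c_0t$. Minimizing quadratic cones are strictly stable and strictly minimizing \cite{HS,Law}. Consequently (see also \cite[\S2]{ES})
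\begin{equation}\label{eq:leaf}
 h(t)=c_0t+b_Ht^{-\gamma}+o(t^{-\gamma}),\qquad b_H>0,\qquad
 0<\psi:=h-th'\approx(1+t)^{-\gamma},
\end{equation}
and the expansion can be differentiated. Here $\gamma$ is the smaller root of $\gamma^2-(m-1)\gamma+m=0$, so $1<\gamma\le2$ and $\gamma<(m-1)/2$. The same holds on the other side with $x$ and $z$ exchanged. Let $\Phi(t,|z|)$ be the parameter $a$ of the leaf through a point, taken with a minus sign on the other side. It is continuous and increasing in $|z|$. On functions of $t$, the operator $\cJ_h$ is an ordinary differential operator $L_h$. It satisfies $L_h\psi=0$ and
\begin{equation}\label{eq:Lh}
 L_h(\psi\xi)=\frac{\psi\,(\omega\xi')'}{(1+h'^2)\,\omega},\qquad
 \omega=\frac{t^ph^q\psi^2}{(1+h'^2)^{3/2}}\approx t^p(1+t)^{q-2\gamma}.
\end{equation}

\smallskip\noindent\emph{(c) The Liouville theorem} \cite[Theorem~1.1 and Remark~1.2]{ES}. Suppose a nonzero stationary integral $n$-varifold in $\R^{n+1}$ is supported in $\{|z|\ge c_0t\}$, and its density at infinity is less than twice that of $V$. Then it is $S(h_a)$ for some $a\ge0$.

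\begin{definition}
A \emph{profile} is a Lipschitz function $u=u(t,y)\ge c_2t$ which is smooth and solves $Q(u)=0$ where it is positive. A function is \emph{monotone} if it depends only on $(t,s)$ and
\[
 0\le u_s/s\le u_t/t\qquad\text{for }s,t>0 .
\]
\end{definition}

If $u\ge ct$ is Lipschitz, the area of $S(u)$ within distance $r$ of the spine is locally $O(r^{m+1})$. A cutoff argument therefore shows that $S(u)$ is stationary when $u$ is a profile. Profiles satisfy the interior estimates $|D^ku|\le C_ku^{1-k}$, with constants depending on the Lipschitz bound. A locally bounded sequence of uniformly Lipschitz profiles subconverges to a profile. The convergence is smooth where the limit is positive, and the hypersurfaces converge as varifolds by the area formula. By the monotonicity formula, blow-ups at a zero and blow-downs are homogeneous of degree one. It follows that
\begin{equation}\label{eq:radial}
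 \text{an entire profile independent of $y$ equals $h_a$ for some $a\ge0$.}
\end{equation}
Indeed, if $u(0)>0$ this is uniqueness for the radial ODE. If $u(0)=0$, the blow-up and blow-down are both $c_0t$, so $S(u)$ is a cone by the monotonicity formula.

\subsection{Proof of existence in Theorem~\ref{thm:connector}}
Fix a radial nonincreasing function $\phi\in C_c^\infty(B_1^\ell)$ with $\phi(0)=1$, and set
\[
 \Omega_\eps=\{(x,y)\in\R^d:t^2<1+\eps\phi(y)\},\qquad X_0=\tfrac14(e_1,e_1)\in\R^{p+1}\times\R^\ell .
\]

\begin{proposition}[Singular solutions on a tube]\label{prop:tube}
There is $\Lambda$ such that, for every small $\eps>0$, there is a monotone profile $u_\eps$ on $\Omega_\eps$ with the following properties.
\begin{enumerate}
\item $u_\eps(0)=0$, $|Du_\eps|\le\Lambda$, and $u_\eps$ is not independent of $y$.
\item $u_\eps$ is constant on $\partial\Omega_\eps$. For $t_0>0$, each of its derivatives is bounded on $\overline\Omega_\eps\cap\{t\ge t_0\}$ independently of $\eps$.
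\item $|u_\eps-c_0t|\le C\min\{\eps^{1/3},\eps t^{-\gamma}\}$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Classification of the singularities]\label{prop:class}\leavevmode
\begin{enumerate}
\item The only monotone profiles homogeneous of degree one are $c_0t$ and $c_1|X|$.
\item Given $\Lambda$, there are $\theta\in(0,1)$ and $\eta_0\in(0,c_1)$ such that every monotone profile on $B_1$ with $|Du|\le\Lambda$ and $|u-c_0t|\le\eta_0$ satisfies
\[
 u_{y_1}(\theta X_0)\ge2u_{y_1}(X_0).
\]
\item Let $u$ be a monotone profile on $\Omega_\eps$ or $\R^d$ which vanishes at $0$ and is not independent of $y$. Then $u>0$ away from $0$, and $\rho^{-1}u(\rho X)\to c_1|X|$ as $\rho\downarrow0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:connector}, except for its last sentence]
For a profile $u$ put
\[
 e(u,\rho)=\rho^{-1}\sup_{B_\rho}|u-c_0t| .
\]
The two propositions give $e(u_\eps,\rho)\le C\eps^{1/3}/\rho$ and $\lim_{\rho\downarrow0}e(u_\eps,\rho)\ge c_1>\eta_0$. Hence there is a largest $\rho_\eps\in(0,1)$ with $e(u_\eps,\rho_\eps)=\eta_0$. Moreover $\rho_\eps\to0$, and $e(u_\eps,\cdot)\le\eta_0$ on $[\rho_\eps,1]$. Along a sequence $\eps\to0$,
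\begin{equation}\label{eq:U}
 \rho_\eps^{-1}u_\eps(\rho_\eps X)\longrightarrow U(X),
\end{equation}
where $U$ is an entire monotone profile with $U(0)=0$, $e(U,1)=\eta_0$, and $e(U,\rho)\le\eta_0$ for $\rho\ge1$.

Since $\eta_0<c_1$, no blow-down of $U$ equals $c_1|X|$. By Proposition~\ref{prop:class}(1), all of them equal $c_0t$. Since $U(0)=0$ and $U\ne c_0t$, \eqref{eq:radial} shows that $U$ depends on $y$. Proposition~\ref{prop:class}(3) now identifies the singular set and the tangent cone at the origin.
\end{proof}

\section{Proposition~\ref{prop:tube}: The Dirichlet problem on a tube}\label{sec:dirichlet}
We prescribe the height $a>0$ at the origin and leave the boundary constant free. Monotonicity is built into the fixed point argument.

\smallskip\noindent\emph{Step 1: bounded domains.}
Fix $0<a,\tau\le\eps$ and put
\[
 \varphi=t^2-\eps\phi(y)+\tau s^2,\qquad\Omega=\{\varphi<1\}.
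\]
For small $\eps$, the function $\varphi$ is monotone and $\Omega$ is smooth and bounded. For every value of the slope in $a^{ij}$ we have $a^{ij}\varphi_{ij}\ge2p-C\eps\ge1$.

Suppose that $a^{ij}(Dv)v_{ij}=f\ge0$ in $\Omega$ and that $v$ equals a constant $b$ on $\partial\Omega$. The maximum principle gives
\begin{equation}\label{eq:barrier}
 0\le b-v\le(\sup f)(1-\varphi),
\end{equation}
which bounds the oscillation of $v$ and its gradient on the boundary. If also $Dv\cdot Df\ge-C_1W^2$ with $C_1>0$, then \eqref{eq:logW} gives
\begin{equation}\label{eq:gradmax}
 \cL\bigl(\log W+C_1(v-\min v)^2\bigr)\ge-C_1+2C_1|Dv|^2/W^2>0\qquad\text{where }|Dv|>1 .
\end{equation}
Thus $\sup|Dv|$ is bounded in terms of $\sup f$ and $C_1$, independently of $\tau$.

Let $\mathcal K$ be the closed convex cone of monotone $w\in C^{1,1/2}(\overline\Omega)$ with $w(0)=0$. Its elements are nonnegative. For $w\in\mathcal K$, let $v=Tw$ solve
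\[
 a^{ij}(Dv)v_{ij}=f:=\frac q{a+w},\qquad v|_{\partial\Omega}\text{ constant},\qquad v(0)=0 .
\]
To obtain $v$, solve with zero boundary data and add a constant. The estimates above and \cite[Chapters~11 and~13]{GT} give existence, and the comparison principle gives uniqueness. In particular $v=v(t,s)$.

Consider $Y=\partial_{y_1}$ on $\Omega\cap\{y_1>0\}$, and $Y=y_1\partial_{x_1}-x_1\partial_{y_1}$ on $\Omega\cap\{x_1,y_1>0\}$. A function of $(t,s)$ is monotone exactly when both of these derivatives are nonnegative. In both cases $Yf\le0$. Also $Yv=0$ on the flat parts of the boundary, and $Yv=|Dv|\,Y\varphi/|D\varphi|\ge0$ on $\partial\Omega$. By \eqref{eq:killing}, $Yv\ge0$. So $T$ maps $\mathcal K$ to itself, and it is continuous and compact by the Schauder estimates.

If $w=\sigma Tw$ with $\sigma\in[0,1]$, then $Dv\cdot Df\ge-qa^{-2}W^2$. All such $w$ are therefore uniformly bounded in $C^1$, and hence in $C^2$. Schaefer's theorem \cite[Theorem~11.3]{GT}, whose proof applies unchanged in a closed convex cone, gives a fixed point $w$. Then $a+w$ solves $Q=0$.

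Letting $\tau\to0$, we obtain a monotone solution $u\ge a$ on $\Omega_\eps$, with $u(0)=a$ and a constant boundary value $b$. It is smooth up to the boundary, with bounds that depend on $a$. From now on $\tau=0$ in $\varphi$.

\smallskip\noindent\emph{Step 2: height bounds.}
Since $\cL(u^2-c_2^2|X|^2)\ge0$, we have $\max_{\partial B_t}u\ge c_2t$ whenever $B_t\subset\Omega_\eps$. The monotonicity of $\varphi$ and $u$ then gives
\[
 u(t,s)\ge u(t,0)=\max_{\partial B_t}u\ge c_2t\qquad\text{in }\Omega_\eps .
\]
By the strong maximum principle $u<b$ in $\Omega_\eps$, so $u(1,0)<b=u(1,1)$. Hence $u$ depends on $y$. As $s\to\infty$, $u$ increases to a positive radial solution on $\{t\le1\}$, which is some $h_A$. In particular $b=h_A(1)>c_0$.

The minimum of $\Phi$ on $S(u)$ is attained at $s=0$. If it were attained in the interior, $S(u)$ would touch a leaf, or the regular part of $V$, from one side. The strong maximum principle and analyticity would then make $u$ independent of $y$. Therefore
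\[
 \Phi(\sqrt{1+\eps},b)\le\Phi\le A\qquad\text{on }S(u).
\]
Over the origin $\Phi=a\le\eps$, so $b\le h_a(\sqrt{1+\eps})\le c_0+C\eps$. By \eqref{eq:leaf} and its analogue on the other side, $|\Phi|\le C\eps^{1/(1+\gamma)}$ on $S(u)$. Together with $u\ge c_2t$ and $\gamma\le2$, this gives the bounds in (3) for $u$.

\smallskip\noindent\emph{Step 3: the singular limit.}
The estimate (a) bounds $|Du|$ on $\{t\le1/2\}$, independently of $a$ and $\eps$. On $\{t\ge1/2\}$ we have $u\ge c_2/2$, and $u\to h_A$ in $C^1$ as $s\to\infty$, with $h_A'\le c_0$. The comparison used in \eqref{eq:barrier} therefore gives $b-u\le C(1-\varphi)$ in this region. Then \eqref{eq:gradmax} gives $|Du|\le\Lambda$, with $\Lambda$ independent of $a$ and $\eps$. Higher derivative bounds on $\{t\ge t_0\}$ follow from the interior and boundary estimates.

Let $u_\eps$ be a subsequential limit as $a\to0$. It inherits all these bounds. It depends on $y$ because the strong maximum principle still gives $u_\eps(1,0)<u_\eps(1,1)$. \qed

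\section{Proposition~\ref{prop:class}: The classification of singularities}\label{sec:classification}
\subsection{Monotone cones}
We prove (1). For $p=q=3$ and $\ell=1$, a classification under a density bound is given in \cite[\S4]{HSp}, using a theorem of Firester--Tsiamis--Wang. The inequality $u_s/s\le u_t/t$ allows a direct argument.

Write $u^2=t^2v(\sigma)$ with $\sigma=s^2/t^2$, so that $v$ is smooth and positive on $[0,\infty)$. Put
\[
 \alpha=uu_t/t=v-\sigma v',\qquad\beta=uu_s/s=v',\qquad N=\alpha(1+\alpha)+\sigma\beta(1+\beta).
\]
Monotonicity says that $0\le\beta\le\alpha$. Since $v=\alpha+\sigma\beta>0$, we have $\alpha>0$. The equation $Q(u)=0$ becomes
\begin{equation}\label{eq:ode}
 2\sigma v(1+\sigma+v)\,v''=-NE,\qquad
 E=p\alpha+\ell\beta-q+\frac{\sigma\beta(1+\beta)}N(\alpha-\beta).
\end{equation}
Regard $E$ as a function of $(\alpha,\beta,\sigma)$ and differentiate along the solution. Using $\alpha'=-\sigma v''$, $\beta'=v''$ and \eqref{eq:ode}, we find
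\begin{equation}\label{eq:E}
 E'+\frac{k(\sigma)}\sigma E=\frac{\alpha(1+\alpha)\beta(1+\beta)}{N^2}(\alpha-\beta)\ge0,\qquad
 k=\frac{(E_\beta-\sigma E_\alpha)N}{2v(1+\sigma+v)} .
\end{equation}
The function $k$ is smooth and $k(0)=\ell/2$. The integrating factor thus vanishes at $\sigma=0$, and we conclude that $E\ge0$. In particular $v$ is concave.

Suppose first that $u>0$ on $\{t=0,\,s>0\}$. We can then repeat the computation with $(t,p,\alpha)$ and $(s,\ell-1,\beta)$ exchanged. This leaves $E$ unchanged, because
\[
 E=(p+1)\alpha+\ell\beta-q-\frac{\alpha^2(1+\alpha)t^2+\beta^2(1+\beta)s^2}{\alpha(1+\alpha)t^2+\beta(1+\beta)s^2},
\]
but it reverses the sign of the right side of \eqref{eq:E}. So $E\le0$, and hence $E\equiv0$. Then $v$ is affine and $\beta=u(0,1)^2>0$. Now \eqref{eq:E} gives $\alpha=\beta$, and $E=0$ gives $u=c_1|X|$.

Otherwise $u=0$ on $\{t=0\}$, and $v$ is bounded because $u$ is Lipschitz. The translates of $u$ in $y$ converge to the profile $\sqrt{v(\infty)}\,t$, so $v$ increases to $q/p$. Hence $p\alpha-q\le-p\sigma\beta$. Since $(\alpha-\beta)/N\le1/(1+\alpha)$,
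\[
 0\le E\le\beta\Bigl[\ell-\sigma\Bigl(p-\frac{1+\beta}{1+\alpha}\Bigr)\Bigr].
\]
Concavity gives $\sigma\beta\to0$ and $\alpha\to q/p$ as $\sigma\to\infty$. The bracket is therefore negative for large $\sigma$, which forces $\beta=0$ there. By analyticity, $u=c_0t$. \qed

\subsection{Growth of the translation Jacobi field}
We prove (2). Let $f=f(t,y)\ge0$ solve $\cJ_{c_0t}f=0$ in the connected set $B^+=B_1\cap\{t>0,\,y_1>0\}$, with $f(X_0)=1$. Put $r=(1+c_0^2)^{1/2}t$ and $w=r^\gamma f$. The equation reads $f_{rr}+mr^{-1}f_r+\Delta_yf+mr^{-2}f=0$, that is,
\[
 w_{rr}+\frac\kappa rw_r+\Delta_yw=0,\qquad\kappa=m-2\gamma>1 .
\]
We may add to $w$ a small multiple of the solution $r^{1-\kappa}$. Hence $w$ can be compared with bounded subsolutions without any condition on $\{r=0\}$.

The function $\ell r^2-|y-e_1/4|^2+1/100$ is a subsolution. For a small fixed $r_0$, it is negative on $\{r\le r_0,\ |y-e_1/4|=1/5\}$. Harnack's inequality gives $w\ge c$ on $\{r=r_0,\ |y-e_1/4|\le1/5\}$. It follows that $w\ge c$ near the point $(r,y)=(0,e_1/4)$.

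Let $\varrho$ be the distance from this point in the variables $(r,y)$. Comparison with the solution $\varrho^{1-\kappa-\ell}-4^{\kappa+\ell-1}$ gives $w\ge c(1/4-\varrho)$ on $\{\varrho<1/4\}$. Therefore
\[
 f(\theta X_0)\ge c\,\theta^{1-\gamma}\qquad\text{for small }\theta>0,
\]
with $c$ independent of $f$. Since $\gamma>1$, we can fix $\theta$ with $c\theta^{1-\gamma}\ge3$.

If no $\eta_0$ worked for this $\theta$, there would be counterexamples $u_i\to c_0t$. The functions $\partial_{y_1}u_i/\partial_{y_1}u_i(X_0)$ are nonnegative solutions of $\cJ_{u_i}f=0$ in $B^+$. By Harnack's inequality they subconverge to a solution $f$ as above with $f(\theta X_0)\le2$, a contradiction. \qed

\subsection{The tangent cone}
We prove (3). By the strong maximum principle, $u_{y_1}>0$ on $\{t>0,\,y_1>0\}$. The set of blow-ups of $u$ at $0$ is connected, so by (1) it consists of just one of the two cones. If this were $c_0t$, then (2) would give $u_{y_1}(\theta^j\rho X_0)\ge2^ju_{y_1}(\rho X_0)$ for some small $\rho$ and all $j$. This contradicts the Lipschitz bound. So the blow-up is $c_1|X|$. Then $u>0$ in a punctured neighborhood of $0$, and by monotonicity everywhere except at $0$. \qed

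\section{Quantitative estimates in the tube}\label{sec:decay}
From now on $\eps\to0$ along the sequence in \eqref{eq:U}. Since $u_\eps>0$ away from the origin, it increases as $s\to\infty$ to a leaf $h_A$ with $A=A_\eps>0$. For the gluing we can afford to lose any fixed power of $\eps$, provided that the exponential rate is uniform.

\begin{proposition}[The end of the tube]\label{prop:decay}
There are constants $C,C_k,\kappa_0>0$ such that, for small $\eps$, we have $u_\eps\ge\eps^C$ on $\{s\ge1\}$ and
\[
 |D^k(u_\eps-h_A)|\le C_k\,\eps^{-C(k+1)}e^{-\kappa_0s}\qquad(t\le1/2,\ s\ge2,\ k\ge0).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the lower bound.}
On $\partial\Omega_\eps$ we have $\partial_{y_1}u_\eps=-\eps\phi_{y_1}|Du_\eps|/|D\varphi|$, and $|Du_\eps|\to c_0$ by Proposition~\ref{prop:tube}. Hence $\partial_{y_1}u_\eps\ge c\eps$ on a boundary patch of fixed size in $\{y_1>0\}$. Away from $\{t=0\}$ the coefficients of $\cJ_{u_\eps}$ are uniformly smooth. The boundary weak Harnack inequality \cite[Theorem~9.27]{GT} and the interior Harnack inequality give $\partial_{y_1}u_\eps(X_0)\ge c\eps$.

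Proposition~\ref{prop:class}(2) applies at every scale $\theta^j\ge\rho_\eps$, so $2^{j}c\eps\le\Lambda$ for all such $j$. Thus $\rho_\eps\ge\eps^C$. By \eqref{eq:U} and monotonicity, $u_\eps\ge\frac12U(0,e_1)\rho_\eps$ on $\{s\ge\rho_\eps\}$. This proves the lower bound.

\smallskip\noindent\emph{Step 2: a supersolution on the leaves.}
Put $\vartheta=(m-1)/2$, so that $\vartheta>\gamma$ and $\vartheta^2-(m-1)\vartheta+m<0$. By \eqref{eq:leaf}, $L_hh^{-\vartheta}\le-ch^{-\vartheta-2}$ for large $t$. For such $t$ put $\xi=h^{-\vartheta}/\psi$. Then $\omega\xi'$ is negative, and it has negative derivative by \eqref{eq:Lh}. Extend $\omega\xi'$ to a function with negative derivative on $(0,\infty)$ that equals $-c\int_0^t\omega$ near zero, and extend $\xi$ by integration. The function $\Psi=\psi\xi$ is smooth, even and positive. It equals $h^{-\vartheta}$ for large $t$, and $L_h\Psi\le-2c_3h^{-2}\Psi$ for some $c_3>0$.

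Since $(t/h)'=\psi/h^2>0$, we can write $\Psi=h^{-\vartheta}G(t/h)$, where $G$ is smooth, even, positive, and equal to one on a neighborhood of $[1/c_0,\infty)$. For a profile $u$ define, where $u>0$,
\[
 \Psi_u=u^{-\vartheta}G(t/u),\qquad\mathcal E(u)=u^2\,\cJ_u\Psi_u/\Psi_u .
\]
The quantity $\mathcal E$ is scale invariant and continuous under $C^2$ convergence. It satisfies $\mathcal E(h_a)\le-2c_3$ for all $a\ge0$.

\smallskip\noindent\emph{Step 3: for small $\eps$, $\mathcal E(u_\eps)\le-c_3$ on $\{s\ge1\}$.}
We combine a blow-up with a Liouville theorem, as in \cite{Sim23}. Suppose the claim fails at points $X_\eps=(x_\eps,s_\eps e_1)$ with $s_\eps\ge1$. By Proposition~\ref{prop:tube}, $x_\eps\to0$ and $r_\eps=u_\eps(X_\eps)\to0$. Also $|x_\eps|\le r_\eps/c_2$. The profiles $r_\eps^{-1}u_\eps((0,s_\eps e_1)+r_\eps X)$ subconverge to an entire profile $\tilde u$.

Since $s_\eps/r_\eps\to\infty$, the limit depends only on $(t,y_1)$ and is nondecreasing in $y_1$. By \eqref{eq:radial}, its limit as $y_1\to-\infty$ is some $h_a$. Hence $\tilde u\ge c_0t$. The density ratio of $S(u_\eps)$ in the ball of radius $1/2$ about the spine point $s_\eps e_1$ tends to the density of $V$. By the monotonicity formula, this bounds the density of $S(\tilde u)$ at infinity. So (c) gives $\tilde u=h_a$ for some $a\ge0$. The convergence is smooth near the rescaled points $X_\eps$, where the height is one. This contradicts Step~2.

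\smallskip\noindent\emph{Step 4: decay.}
Write $u=u_\eps$. We have $u\le C$ and $|D\log W|+|D\log\Psi_u|\le C/u$. For a small fixed $\kappa_0>0$ it follows that
\[
 \cJ_u(\Psi_ue^{-\kappa_0s})\le(-c_3+C\kappa_0)u^{-2}\Psi_ue^{-\kappa_0s}<0\qquad\text{on }\{s\ge1\}.
\]
The function $u_{y_1}$ solves $\cJ_uu_{y_1}=0$ and is bounded by $\Lambda$. It vanishes on $\{t=1,\,s\ge1\}$ and tends to zero as $s\to\infty$. The maximum principle holds for $\cJ_u$ in this region because $\Psi_u\ge c$ is a positive supersolution. Comparing $\pm u_{y_1}$ with $(Ce^{-\kappa_0s}+\sigma)\Psi_u$ and letting $\sigma\downarrow0$, we get
\[
 |u_{y_1}|\le Cu^{-\vartheta}e^{-\kappa_0s}\le\eps^{-C}e^{-\kappa_0s}.
\]
Integration in $s$ gives the case $k=0$. The other cases follow from interior estimates, on balls of radius $\eps^C$, for the linear equation satisfied by $u-h_A$.
\end{proof}

\section{Accumulating singularities}\label{sec:gluing}
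\subsection{The conformal factor and the insertions}
Let $u=u(t,y)\ge0$ be smooth where it is positive. Following \cite{HSp}, define over $\{u>0\}$
\begin{equation}\label{eq:F}
 F[u]=\frac{uQ(u)}{nW^2}\,(\zeta-1)\,\chi(4|\zeta-1|),\qquad\zeta=|z|/u,
\end{equation}
and put $F[u]=0$ over $\{u=0\}$. On $S(u)$ we have $F[u]=0$ and $n\,\partial_\nu F[u]=Q(u)/W$. Hence, away from the spine, $S(u)$ is minimal for $e^{2F[u]}g_{\rm euc}$. If $|D^ju|\le C_ju^{1-j}$ for $1\le j\le k+1$, the product rule gives
\begin{equation}\label{eq:Fest}
 |D^kF[u]|\le C\sum_{j=0}^ku^{1-k+j}|D^jQ(u)|,
\end{equation}
where $C$ depends on $k$ and the $C_j$.

We first insert one conical singularity into a leaf by a compactly supported modification.

\begin{proposition}[Insertion]\label{prop:insert}
There are $A_i\downarrow0$ and uniformly Lipschitz functions $v_i\ge c_2t$ on $\R^d$, smooth and positive away from $0$, such that:
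\begin{enumerate}
\item $v_i=h_{A_i}(t)$ for $|X|\ge|\log A_i|^{-3}$;
\item near $0$, $v_i$ is a profile with $v_i(0)=0$ and blow-up $c_1|X|$;
\item $F[v_i]\to0$ in $C^k(\R^{n+1})$ for every $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $L=(\log\eps)^2$ and
\[
 \tilde v=h_A+\chi(4t)\chi(s/L)(u_\eps-h_A).
\]
The support of $Q(\tilde v)$ lies in the union of two regions. On $\{1/4\le t\le1/2,\ s\le2L\}$ the heights are comparable to one, and $|D^k(u_\eps-h_A)|\le C_k\eps$ by Proposition~\ref{prop:tube}(3) and interior estimates. On $\{t\le1/2,\ L\le s\le2L\}$ the heights are at least $\eps^C$. There Proposition~\ref{prop:decay} shows that each derivative of $u_\eps-h_A$ is $O(\eps^N)$ for every $N$. By \eqref{eq:Fest}, $\|F[\tilde v]\|_{C^k}\le C_k\eps$.

Set $v(X)=L^{-3}\tilde v(L^3X)$. The expression \eqref{eq:F} is scale invariant, so
\[
 \|F[v]\|_{C^k}\le C_k\eps L^{3k}\longrightarrow0 .
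\]
Outside the ball of radius $3L^{-2}$, $v$ is the leaf with parameter $L^{-3}A$. Since $\eps^C\le A\le1$, we have $|\log(L^{-3}A)|\le CL^{1/2}$. This gives (1) for small $\eps$, and (2) follows from Proposition~\ref{prop:class}(3).
\end{proof}

\subsection{The background}
The next statement is a version of the radial corrector construction of \cite[\S6]{HSp} for an arbitrary closed subset of $\R^\ell$.

\begin{proposition}[Modulated leaves]\label{prop:background}
Given constants $M_j$, $j\ge1$, there are numbers $1>\tau_1>\tau_2>\dots>0$ with the following property. Let $\eta\in C^\infty(\R^\ell;[0,\tau_1])$ satisfy $|D^j\eta|\le M_j$. Then there is a Lipschitz function $u_b\ge c_0t/2$, vanishing exactly on $\{t=\eta=0\}$ and smooth elsewhere, such that:
\begin{enumerate}
\item $u_b=c_0t$ for $t\ge2\eta^2$, and everywhere $|u_b-c_0t|\le\eta^3$ and $|Du_b|\le c_0+\eta$;
\item over any open set where $\eta$ is a positive constant, $u_b=h_a(t)$ for $t\le\eta^2$, with $a=e^{-1/\eta}$;
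\item $|D^jF[u_b]|\le\eta$ for $j\le k$ wherever $0<\eta\le\tau_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $\{\eta>0\}$ put $a=e^{-1/\eta}$ and $R=\eta^2$, so that $|D^ja|\le C_jaR^{-j}$. We work on $\{t\le3R\}$ and set $\varrho=a+t$ and $\lambda=\varrho/R\le4$. For a product $\mathsf m$ of powers of $a,\varrho,R$, write $f=\cO(\mathsf m)$ if $f$ is smooth, radial in $x$, and
\[
 |D_x^iD_y^jf|\le C_{ij}\,\mathsf m\,\varrho^{-i}R^{-j}\qquad\text{for all }i,j .
\]
All constants depend on $\eta$ only through the $M_j$.

The function $u_0=h_{a(y)}(t)$ is comparable to $\varrho$. It satisfies $u_0=\cO(\varrho)$ and $D_yu_0=\psi(t/a)Da=\cO(a/R)$. Each slice of $u_0$ solves the radial equation, so $Q(u_0)=\cO(a\varrho^{-2}\lambda)$.

By \eqref{eq:Lh}, the smooth radial solution of $L_hw=f$ with $w(0)=0$ is
\[
 w(t)=\psi(t)\int_0^t\frac1{\omega(t')}\int_0^{t'}\frac{(1+h'^2)\,\omega f}{\psi}\,dt''\,dt' .
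\]
If $|f|\le(1+t)^{J-2}$ with $J\ge1$, the outer integrand is at most $C(1+t')^{\gamma+J-1}$, so $|w|\le C_J(1+t)^J$. Interior estimates give the corresponding derivative bounds. In the variables $(x/a,y)$, the $y$-derivatives commute with $L_h$ and still cost a factor $R^{-1}$ each. Hence $L_{h_a}^{-1}$ maps $\cO(a\varrho^{-2}\lambda^J)$ to $\cO(a\lambda^J)$.

Define $w_J=-L_{h_a}^{-1}Q(u_{J-1})$ and $u_J=u_{J-1}+w_J$. We claim that, where $\eta$ is small depending on $J$,
\begin{equation}\label{eq:induction}
 w_J=\cO(a\lambda^J),\qquad Q(u_J)=\cO(a\varrho^{-2}\lambda^{J+1}).
\end{equation}
The first bound follows from the second at order $J-1$. For $v=u_{J-1}+\sigma w_J$ with $\sigma\in[0,1]$, we then have $v-u_0=\cO(a\lambda)=\cO(\varrho\,a/R)$. In particular $v\ge u_0/2$ for small $\eta$. Every term of $\cJ_v-L_{h_a}$ contains either a $y$-derivative or a factor $v-u_0$, possibly differentiated. Each of these gains a factor $\lambda$, so this operator maps $\cO(\mathsf m)$ to $\cO(\mathsf m\varrho^{-2}\lambda)$. The identity
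\[
 Q(u_J)=\int_0^1(\cJ_v-L_{h_a})w_J\,d\sigma
\]
proves \eqref{eq:induction}.

For numbers $\tau_{J+1}\le\tau_J/4$ still to be chosen, set
\[
 \hat u=u_0+\sum_{J\ge1}\chi(\eta/\tau_J)\,w_J,\qquad u_b=c_0t+\chi(t/R)(\hat u-c_0t),
\]
and put $u_b=c_0t$ where $\eta=0$. The cutoffs are $\cO(1)$, uniformly in the $\tau_J$. Where $\tau_{J+1}\le\eta\le\tau_J$, we have $\hat u=u_J+\cO(a\lambda^{J+1})$. On the collar $R\le t\le2R$ we have $\hat u-c_0t=\cO(a)$ and $\lambda\approx1$. So $Q(u_b)=\cO(a\varrho^{-2}\lambda^{J+1})$ in this range of $\eta$. With \eqref{eq:Fest} we obtain
\[
 |D^jF[u_b]|\le C_JaR^{-J-1}\quad(j\le J),\qquad|u_b-c_0t|\le C_Ja,\qquad|Du_b|\le c_0+C_Ja/R,
\]
where $C_J$ does not depend on the $\tau$'s. Choose $\tau_J$ so small that, for $\eta\le2\tau_J$, the construction is valid through order $J+1$ and $C_Je^{-1/\eta}\eta^{-2J-2}\le\eta$. This proves (1) and (3). Where $\eta$ is locally constant, $Q(u_0)=0$ and all $w_J$ vanish, which proves (2).
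\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(1) and (2)}
Enumerate $P=\{y_k\}$. Choose open balls $B_k$ centered at $y_k$ whose closed doubles are disjoint, contained in $\R^\ell\setminus K$, and locally finite there. For each $k$ take a bump function supported in $2B_k$ and equal to one on $\overline B_k$. Add countably many bump functions whose positivity sets have union $\R^\ell\setminus(K\cup\bigcup_k\overline B_k)$. List all of them as $\phi_1,\phi_2,\dots$, each with maximum one, and put
\[
 \eta=\sum_j\eta_j\phi_j,\qquad0<\eta_j\le\eta_*2^{-j}/\|\phi_j\|_{C^j},\qquad\eta_*\le1 .
\]
Then $\eta$ is smooth, $\{\eta=0\}=K$ and $\eta\le\eta_*$. Its derivatives have bounds $M_j$ that do not depend on $\eta_*$ or on the coefficients. Take $\eta_*\le\tau_{k_0}$, small compared with $\delta$.

On $B_k$, the function $\eta$ equals one of the coefficients, a different one for each $k$. Choose this coefficient to be $|\log A_{i(k)}|^{-1}$. Here $i(k)$ is so large that the constraint above holds, that $\eta^3$ is less than the radius of $B_k$, and that
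\begin{equation}\label{eq:choice}
 \|F[v_{i(k)}]\|_{C^{k_0+k}}\le2^{-k}\eta_* .
\end{equation}
Let $u_b$ be given by Proposition~\ref{prop:background}. It equals $h_{A_{i(k)}}$ on $\{t\le\eta^2,\ y\in B_k\}$. Define $u$ by replacing $u_b$ with $v_{i(k)}(x,y-y_k)$ in the ball of radius $\eta(y_k)^3$ about $(0,y_k)$, for every $k$. Then $u\ge ct$ is Lipschitz. It vanishes exactly on $\{0\}\times(K\cup P)$ and is smooth elsewhere.

The function $F=F[u]$ is the sum of $F[u_b]$ and the translates of the $F[v_{i(k)}]$. By Proposition~\ref{prop:background}(3), every derivative of $F[u_b]$ tends to zero with $\eta$. So $F[u_b]$ is smooth and flat on $\{y\in K\}$. By \eqref{eq:choice} the remaining series converges in every $C^j$, and each of its terms vanishes near $\{y\in K\}$. Near $y_k$ we have $Q(u)=0$, so $F=0$. The support of $F$ and the set where $\Sigma$ and $V$ differ lie within distance $C\eta_*^2$ of the spine, and $\|F\|_{C^{k_0}}\le C\eta_*$. This proves (2).

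The hypersurface $\Sigma$ is $g$-minimal away from the spine, and its area within distance $r$ of the spine is locally $O(r^{m+1})$. It is therefore stationary. Its tangent cone at $y_k$ is $C_{p+\ell,q}$, by Proposition~\ref{prop:insert}(2). If $y_0\in K$, then in $B_\rho(y_0)$ it agrees with $V$ outside the $C\rho^2$-neighborhood of the spine. Its area in that neighborhood is $o(\rho^n)$. So the unique tangent cone at $y_0$ is $V$, with multiplicity one. This proves (1). \qed

\section{The area-minimizing property}\label{sec:minimizing}
\subsection{A criterion in terms of the gradient}
\begin{proposition}[Subcalibration]\label{prop:calib}
For each $q\ge1$ there is $\eps_q>0$ with the following property. Let $u\ge ct$ be Lipschitz on $\R^d$ and smooth where positive, with $F[u]$ smooth. If
\[
 |Du|^2\le q/200\qquad\text{and}\qquad|uQ(u)|\le\eps_q,
\]
then $S(u)$ is area-minimizing for $e^{2F[u]}g_{\rm euc}$.
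\end{proposition}

\begin{proof}
Put $\mu=|Du|^2$, $\mathsf e=uQ(u)$, $\zeta=|z|/u$, $\zeta_0=e^{-1/q}$ and $f(\zeta)=\max\{\zeta,\zeta_0\}^{-2}$. At each base point let $G(\zeta)$ solve
\[
 G'+qG/\zeta=(q+\mathsf e)f-\mu\zeta f',\qquad G(1)=1,
\]
and define on $\{x\ne0\}$ the vector field
\[
 Z=W^{-1}\bigl(-f\,Du+G_+\,z/|z|\bigr).
\]
On $S(u)$ we have $Z=\nu$. Since $\dv(Du/W)=(q+\mathsf e)/(uW)$, the first term of $Z$ has divergence
\[
 -\frac{(q+\mathsf e)f-\mu\zeta f'}{uW}<0 .
\]
Thus $\dv Z=0$ where $G>0$ and $\dv Z<0$ where $G<0$. The function $\zeta^qG$ is increasing, so the second case occurs only in $\{|z|<u\}$. We will show that $|Z|\le e^{nF}$, that is,
\begin{equation}\label{eq:comass}
 \Delta:=(1+\mu)e^{2nF}-\mu f^2-G_+^2\ge0 .
\end{equation}

\smallskip\noindent\emph{Step 1: the case $\mathsf e=0$.}
Here $F=0$. For $\zeta=e^\lambda\ge\zeta_0$, put $I=\int_0^\lambda e^{-(q-1)\sigma}d\sigma$. Then $\zeta G=1+(1+2\mu)I$, and
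\[
 \zeta^2\Delta=e^{2\lambda}+2\mu\sinh2\lambda-\bigl(1+(1+2\mu)I\bigr)_+^2 .
\]
If $\lambda\ge0$, then $\lambda\ge I+(q-1)I^2/2$. Using $e^{2\lambda}\ge1+2\lambda+2\lambda^2$, $\sinh2\lambda\ge2\lambda$ and $\mu\le q/200$, we get
\[
 \zeta^2\Delta\ge2\lambda^2+(1+2\mu)(q-2-2\mu)I^2\ge\lambda^2/2 .
\]
Also $\Delta\to1+\mu$ as $\zeta\to\infty$.

If $\lambda=-\sigma$ with $0\le\sigma\le1/q$, then $-I\ge\sigma+(q-1)\sigma^2/2$. On $[0,1]$ we have $e^{-2\sigma}\ge1-2\sigma+1.1\sigma^2$ and $2\sinh2\sigma\le4\sigma+4\sigma^2$. Hence
\[
 \zeta^2\Delta\ge\sigma^2\Bigl[1.1-4\mu+(1+2\mu)(q-1)-(1+2\mu)^2\Bigl(1+\frac{q-1}{2q}\Bigr)^2\Bigr].
\]
The bracket is at least $0.05$ for $q=1$ and at least $0.4$ for $q=2$. For $q\ge3$ it is at least $q-2.15-15\mu\ge0.6$.

For $\zeta\le\zeta_0$ we have $G=\frac q{q+1}\zeta_0^{-2}\zeta-B\zeta^{-q}$ for a constant $B$. Since $\zeta_0G(\zeta_0)\le1-\frac1q<\frac q{q+1}$, we have $B\ge c(q)>0$. So $G$ is increasing on this interval and negative near zero, and $\Delta\ge\Delta(\zeta_0)$. Altogether,
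\begin{equation}\label{eq:strict}
 \Delta\ge c(q)\min\{1,(\zeta-1)^2\}\qquad\text{when }\mathsf e=0 .
\end{equation}

\smallskip\noindent\emph{Step 2: small $\mathsf e$.}
The function $G$ changes by $\mathsf e\,\zeta^{-q}\int_1^\zeta\sigma^qf(\sigma)\,d\sigma$. For small $\mathsf e$ it remains negative on a fixed interval $(0,\zeta_1]$. Hence $G_+^2$ and $(1+\mu)e^{2nF}$ both change by $O(|\mathsf e|)$, uniformly in $\zeta$. Near $\zeta=1$ both changes equal $2\mathsf e(\zeta-1)+O(|\mathsf e|(\zeta-1)^2)$, by \eqref{eq:F}. So \eqref{eq:strict} implies \eqref{eq:comass} if $\eps_q$ is small.

\smallskip\noindent\emph{Step 3: comparison.}
Let $E=\{|z|<u\}$, and let $E'$ be a set of locally finite perimeter which agrees with $E$ outside a compact subset of a ball $\mathcal B$. The field $Z$ is bounded and locally Lipschitz on $\{x\ne0\}$, and $(1_{E'}-1_E)\dv Z\ge0$. Apply the divergence theorem to $(1-\chi(t/r))Z$ and let $r\to0$. The cutoff error is $O(r^p)$. Using $|Z|\le e^{nF}$, and $F=0$ on $S(u)$, we obtain
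\[
 \int_{\partial^*E'\cap\mathcal B}e^{nF}\,d\mathcal H^n\ge\mathcal H^n(S(u)\cap\mathcal B)=\int_{S(u)\cap\mathcal B}e^{nF}\,d\mathcal H^n .
\]
So $E$ minimizes the perimeter in the conformal metric, and its boundary is area-minimizing.
\end{proof}

\subsection{The gradient bound}
The inequality $u\ge c_2t$ keeps a profile almost on one side of $V$ when $\ell$ is small compared with $p$. This is enough for a Bernstein argument.

\begin{lemma}\label{lem:gradient}
If $p\ge400\ell^2$, every entire profile satisfies $|Du|^2\le1400\,q\,p^{-1/3}$.
\end{lemma}

\begin{proof}
Put $\delta_0=1/(10\sqrt p)$, so that $(\ell+1)/p\le\delta_0\le1/200$. On $\{u>0\}$ define
\[
 \Xi=\frac{qt^2}{pu^2}\le\frac dp\le1+\delta_0,\qquad\Gamma=1+2\delta_0-\Xi\in[\delta_0,2].
\]
The function $|Du|\,\Gamma^{-2/3}$ is bounded, and invariant under dilations and under translations in $y$. Normalize a maximizing sequence of points so that $u=1$ and $y=0$ there, and pass to a limit profile. We may thus assume that the supremum is attained at a point where $u=1$. We compute at that point, and write $\mu=|Du|^2>0$.

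Choose an orthonormal frame with first vector $Du/|Du|$, and put $\mathsf S=\sum_{i,k\ge2}u_{ik}^2$. By \eqref{eq:killing},
\[
 \tfrac12\cL\mu\ge a^{ij}u_{ik}u_{jk}-q\mu\ge|\nabla|Du||^2+\mathsf S-q\mu,\qquad\text{so}\qquad
 \frac{\cL|Du|}{|Du|}\ge\frac{\mathsf S}\mu-q .
\]
Since $|\nabla t|\le1$, we also have
\begin{align*}
 \cL\Xi&=\frac qp\Bigl(2p-2qt^2+2|\nabla t|^2-8t\langle\nabla t,\nabla u\rangle+6t^2|\nabla u|^2\Bigr)\\
 &\ge2q\Bigl(1-\Xi-\frac1{3p}\Bigr)\ge2q(\Gamma-3\delta_0).
\end{align*}
At the maximum, $\cL|Du|/|Du|\le\Gamma^{-2/3}\cL\Gamma^{2/3}$. Combining these inequalities gives
\begin{equation}\label{eq:bernstein}
 \frac{\mathsf S}\mu+\frac29\frac{|\nabla\Xi|^2}{\Gamma^2}\le q\Bigl(\frac{4\delta_0}\Gamma-\frac13\Bigr).
\end{equation}
In particular $\Gamma\le12\delta_0$, so $\Xi\ge0.95$. Since $\nabla\log|Du|=-\frac23\nabla\Xi/\Gamma$ at the maximum, \eqref{eq:bernstein} also gives
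\begin{equation}\label{eq:three}
 \mathsf S\le4q\mu,\qquad u_{11}^2/W^2\le8q\mu,\qquad|\nabla\Xi|^2\le54q\delta_0^2<q/p .
\end{equation}

The $p$ directions tangent to the sphere $\{|x|=t\}$ are orthogonal to $Du$, and each contributes $u_t/t$ to $\cL u=q$. The direction of $Du$ contributes $u_{11}/W^2$. The remaining $\ell$ directions contribute at most $\sqrt{\ell\mathsf S}$ in absolute value. So $|pu_t/t-q|\le5\sqrt{\ell q\mu}$, and therefore
\[
 |u_t|\le\sqrt\Xi\,\bigl(\sqrt{q/p}+5\sqrt{\ell\mu/p}\bigr).
\]
Suppose $\mu\ge25q/p$. Then $|u_t|\le|Du|/2$. The component of $D\Xi=2\Xi(Dt/t-Du)$ orthogonal to $Du$ then has squared length at least $3\Xi^2/t^2=3\Xi q/p$. This contradicts \eqref{eq:three}. Hence $\mu<25q/p$ at the maximum point, and everywhere
\[
 |Du|^2\le25\,\frac qp\,(2/\delta_0)^{4/3}\le1400\,q\,p^{-1/3}.\qedhere
\]
\end{proof}

\subsection{End of the proofs of Theorems~\ref{thm:main} and~\ref{thm:connector}}
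Choose $C_*\ge400$ with $1400\,C_*^{-1/3}\le1/400$, and let $p\ge C_*\ell^2$. By Lemma~\ref{lem:gradient}, every entire profile satisfies $|Du|^2\le q/400$. The connector $U$ is an entire profile and $F[U]=0$, so $M$ is area-minimizing by Proposition~\ref{prop:calib}. This completes the proof of Theorem~\ref{thm:connector}.

Next we claim that
\[
 \limsup_{\eps\to0}\ \sup_{t\le1/2}|Du_\eps|^2\le q/400 .
\]
Take points $X_\eps\ne0$ in this region, and pass to a subsequence along which $u_\eps(X_\eps)$ converges. If the limit is positive, then $|Du_\eps(X_\eps)|^2\to q/p$. If it is zero, translating in $y$ and rescaling by $u_\eps(X_\eps)$ produces an entire profile, with smooth convergence near the rescaled points. The claim follows in both cases.

In Proposition~\ref{prop:insert}, the terms in which a derivative falls on a cutoff tend to zero. Hence $|Dv_i|^2\le q/200$ for large $i$. For small $\eta_*$ we also have $|Du_b|^2\le(c_0+\eta_*)^2\le q/200$. Finally, by \eqref{eq:F}, the glued function satisfies $|uQ(u)|\le nW^2u\sup|DF|$, and $u\le C$ wherever $Q(u)\ne0$. So $|uQ(u)|\le C\eta_*\le\eps_q$ if $\eta_*$ is small. Proposition~\ref{prop:calib} now proves Theorem~\ref{thm:main}(3). \qed

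\end{document}
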